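\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\d{{\rm d}}
\def\mi{{\rm i}}
\def\e{{\rm e}}
\def\Re{\mathop{\rm Re}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\def\val{\mathop{\rm val}\nolimits}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\cT{{\mathcal T}}
\def\cB{{\mathcal B}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}

\title{From exact WKB to the tameness of\\ singular quantum perturbation theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the spectral data of one-dimensional Schr\"odinger operators with polynomial potentials are tame functions of all the coupling constants at once. The Cauchy data of the exact WKB solutions, as functions of the complex coefficients of the potential, are definable in an o-minimal structure. So are each eigenvalue, each eigenfunction, and the spectral determinants and integer zeta-values below any given level. Multiple wells and arbitrary confluences of turning points are included. As one consequence, the number of avoided crossings of two given levels, along any line of potentials, is bounded in terms of the degree and the quantum number alone.
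\end{abstract}

\section{Introduction}

Our aim is a single statement that controls every singular perturbation limit of a one-dimensional polynomial oscillator.

The standard example of such a limit is $g\to0$ in $-\d^2/\d q^2+q^M+gq^N$, with $N>M$. Already for $q^2+gq^4$ the perturbation series diverge \cite{BW}. Voros \cite{V} showed by exact WKB analysis that the spectral determinant acquires an essentially singular prefactor, with logarithmic ``anomalies'' for special exponents. He proposed to continue towards complex parameters and higher orders. We take up the general equation
\beq\label{SE}
\Psi''(q)=Q(q)\,\Psi(q),\qquad Q=V+\lambda\ \mbox{ a polynomial of degree }N .
\eeq

By Symanzik scaling, the singular limits are those in which some coefficients of a monic $Q$ tend to infinity. Turning points may then gather on several nested scales, wells may be separated by real instantons, and one coupling may be exponentially small in another. No list of asymptotic formulae exhausts these regimes, but one can ask for a finiteness property valid in all of them.

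The appropriate notion is o-minimality \cite{DM}. Given a family of real functions, a set is {\sl definable\/} if it is obtained from their graphs and from semialgebraic sets by finitely many Boolean operations, products and projections. A function is definable if its graph is, and $\C$ is identified with $\R^2$. The resulting structure is {\sl o-minimal\/} if every definable subset of $\R$ is a finite union of points and intervals. Limits and derivatives of definable functions are definable. In an o-minimal structure, the sets of a definable family have a uniformly bounded number of connected components. The basic example is $\R_{\rm an,exp}$, generated by $\exp$ and the analytic functions restricted to cubes.

Put $\Pi=Q^{1/2}$, and call a path {\sl horizontal\/} if $\Pi\,\d q$ is real along it. Let $\cU$ be the set of monic complex polynomials $Q$ of degree $N$, with a choice of $Q(0)^{1/4}$, such that the zeros of $Q$ and the origin are $N+1$ distinct points, no two of which are joined by a horizontal path. This set is open and dense. For $Q\in\cU$, the horizontal ray from $p=0$ along which $\int\Pi\,\d q$ increases runs to infinity. It carries a unique solution with the asymptotic form
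\beq\label{WKB}
\Psi_p(q)\sim\Pi(q)^{-1/2}\exp\Bigl(-\int_p^q\Pi\,\d q'\Bigr),\qquad q\to\infty .
\eeq
This is the exact WKB solution in the normalization based at $q=0$ of \cite{V}. We set
\[
J(Q)=\bigl(\Psi_0(0),\Psi_0'(0)\bigr).
\]

\begin{theorem}\label{T1}
There is an o-minimal structure $\R_{\rm WKB}$, containing $\R_{\rm an,exp}$, in which $J:\cU\to\C^2$ is definable for every $N$.
\end{theorem}

\begin{theorem}\label{T2}
Fix $k\ge0$ and an even $N>2$. Let $V$ range over all real polynomials of degree $N$ with positive leading coefficient, and let $E_0(V)<E_1(V)<\cdots$ be the spectrum of $-\d^2/\d q^2+V$ on $\R$. The following are definable in $\R_{\rm WKB}$:
\begin{enumerate}
\item[(i)] $E_k(V)$, and its normalized eigenfunction as a function of $(V,q)$;
\item[(ii)] for each integer $n\ge1$, the zeta-value $\sum_j(E_j(V)+\lambda)^{-n}$, as a function of $V$ and of real $\lambda\ge-E_k(V)$, off its poles;
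\item[(iii)] for even $V$, the zeta-regularized determinants $D^\pm(\lambda)$ of \cite{V}, on the same range.
\end{enumerate}
\end{theorem}

As a concrete example, consider any line $V+gW$ of such potentials. Theorem~\ref{T2} implies that the gap $E_{k+1}-E_k$ is either constant or has at most $C(N,k)$ critical points in $g$. This bounds the number of avoided crossings, however large the coefficients of $V$ and $W$ are and however narrow the gaps become.

For the classical actions $\int\Pi\,\d q$, finiteness of this kind goes back to Varchenko and Khovanskii \cite{VK}, and definability follows from \cite{CLR}. Douglas, Grimm and Schlechter \cite{DGS} raised the question for quantum energy levels. For a fixed potential the eigenfunctions are Pfaffian \cite{GSV}, but this says nothing about the couplings. Grimm, Ravazzini and van Vliet \cite{GRV} observed that an eigenvalue which is Borel summable in one coupling is definable in the structure $\R_{\mathcal G}$ of \cite{DS}, and they left open the cases with a Stokes phenomenon. Related results for a fixed differential equation or series are in \cite{RSS,PS,EK}.

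The difficulty is that the solutions (\ref{WKB}) are not uniformly Borel summable. Their Laplace path may approach a Stokes ray, or be pinched between singularities. We therefore compare suitable solutions with {\sl both\/} lateral Borel sums. They differ from one by exponentials $\e^{-Z}$ with $\Im Z\to+\infty$, and from the other by exponentials with $\Im Z$ bounded above. No exponential is of both kinds, and this forces formal identities to be exact. Resolution of singularities and a count of valuations then yield finiteness.

The paper is organized as follows. Sec.~2 collects the prerequisites. Sec.~3 introduces the two-sided functions just described and proves a finiteness theorem for them. Sec.~4 expresses $J$ through such functions in every singular regime, and proves Theorem~\ref{T1}. Sec.~5 derives the results on spectral functions.

\section{Some notions from exact WKB theory and tame geometry}

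\subsection{Rays and recessive solutions}

Integrals of $\Pi\,\d q$ are called {\sl actions}. The metric $|\Pi\,\d q|$ is complete, and flat away from the zeros of $Q$. ``Straight'' and ``flat distance'' refer to this metric. A {\sl ray of direction\/} $\theta$ from $p$, for a chosen branch of $\Pi$, is a path along which $\int_p\Pi\,\d q=\sigma\e^{\mi\theta}$ with $\sigma\ge0$. If $|\theta|<\pi/2$ and the ray avoids the zeros, it tends to infinity in one of the $N+2$ Stokes sectors, called its {\sl end}, and it carries a solution (\ref{WKB}). Solutions with the same end are proportional, and solutions with adjacent ends are independent.

A function $F(\hbar,t)$ is {\sl summable in the direction\/} $\theta$, near $t_0$, if it is holomorphic with a uniform Gevrey-1 expansion in $\hbar$, for $t$ near $t_0$ and $\hbar$ in a small sector of opening $>\pi$ bisected by $\theta$. Besides the Liouville--Green estimates \cite{O}, we use the following facts.

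\medskip\noindent(W1) \cite{St} Two points are joined by at most one straight segment. An arc transversal to the lines of a given direction meets each of them at most once. Distinct rays of the same direction issued from one zero have distinct ends. If $\Re\int\Pi\,\d q$ increases along a path, its increment is at most the flat distance between the endpoints.

\medskip\noindent(W2) \cite{BS} For $Q\in\cU$, the horizontal lines through the zeros and the origin cut the plane into half-planes and $N$ strips. The actions across the strips are local coordinates. For each of the finitely many gluing patterns they can be prescribed freely in ${\mathbb H}^N$, where ${\mathbb H}$ is the upper half-plane. So $\cU$ is a finite union of images of ${\mathbb H}^N$ under holomorphic maps inverse to the strip actions.

\medskip\noindent(W3) \cite{S} Let $S$ be the primitive of $\Pi$ whose expansion at infinity, in powers of $q$ and one multiple of $\log q$, has no constant term. For monic $Q$, the recessive solution asymptotic to $\Pi^{-1/2}\e^{-S}$ in a given sector is entire in $q$ and in the coefficients. We call it {\sl canonical}.

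\medskip\noindent(W4) \cite{DLS} Suppose that the ray of direction $\theta$ of a monic polynomial $P_0$, issued from $q_0$, avoids the zeros. For $Q=P/\hbar^2$, the quotient of the two sides of (\ref{WKB}), taken with that end, is summable in the direction $\theta$ near $(q,P)=(q_0,P_0)$, with constant term 1. (The estimates involve only a zero-free flat sector around the ray, and bounds on it which are locally uniform in $P$.)

\medskip\noindent(W5) (Ramis--Sibuya \cite{LR}) Bounded holomorphic functions on sectors covering a punctured disc, whose differences are $O(\e^{-c/|\hbar|})$, have a common Gevrey-1 expansion. This holds uniformly in parameters.

\subsection{O-minimal structures}

\noindent(O1) (Lion \cite{L}, building on \cite{W99}) For each $n$, let ${\mathcal F}_n$ be an algebra of real analytic functions on $\R^n$ containing the affine functions. Suppose this family is stable under partial derivatives, affine substitutions, and inversion of nowhere vanishing elements. If every map in $({\mathcal F}_n)^n$ has finitely many regular zeros, then the family generates an o-minimal structure.

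\medskip\noindent(O2) \cite{DS} The structure $\R_{\mathcal G}$ is o-minimal and polynomially bounded. So a definable function which is $O(\tau^\infty)$ as $\tau\to0^+$ vanishes for small $\tau$. If $F$ is summable in the direction $\theta$, then $F(\e^{\mi\theta}\tau(1+u),t)$ is definable in $\R_{\mathcal G}$ for small $\tau>0$ and small complex $u$, $t-t_0$. Thus $F$ is definable on a narrow sector around $\theta$, for $t$ near $t_0$ (see also \cite{PS}).

\medskip\noindent(O3) \cite{CLR} Parametric integrals of semialgebraic functions are definable in $\R_{\rm an,exp}$.

\subsection{Singular regimes and charts}

We represent a singular regime by a point over a nonstandard extension ${}^*\C$, that is, by a sequence modulo an ultrafilter. ``Finite'' and ``infinitesimal'' have their usual meanings. The natural valuation is written $\val$; it is positive on infinitesimals and zero on the other finite numbers.

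A {\sl chart\/} is a system of coordinates $(X,Y)=(X_1,X_2,\dots;Y_1,\dots,Y_n)$ together with a marked infinitesimal point, called {\sl the point}. We require the $X_i$ to be non-zero there, with $\Q$-linearly independent valuations. We fix branches of $\log X_i$ with finite imaginary parts, whose standard parts are $\theta_i$. A {\sl polysector\/} of direction $\theta$ is a set
\[
0<|X_i|<\delta,\qquad|\arg X_i-\theta_i|<\delta,\qquad|Y_j|<\delta .
\]
A standard holomorphic function on some such polysector is {\sl smooth\/} if all its derivatives are bounded. It then has a value at the point, a Taylor series $\hat f$ at the origin, and a restriction to each {\sl face\/} $\{X_i=0,\ i\in I\}$. The case $I=\emptyset$ counts as a face. The function is a {\sl unit\/} if $\hat f(0)\ne0$. ``Analytic'' means holomorphic in a full neighborhood of the origin, and ``monomial'' means monomial in $X$.

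We allow the following changes of chart, provided that the new coordinates are infinitesimal at the point:
\begin{enumerate}
\item[(a)] $\log X=M\log X'$, with $M$ a nonsingular matrix of non-negative integers;
\item[(b)] $Y_j=X^\alpha(c+Y_j')$, with $X^\alpha\ne1$ and $c\in\C$;
\item[(c)] renaming $Y_j$ as an $X$-variable, if $\val Y_j$ is independent of the $\val X_i$;
\item[(d)] restriction to $Y_j=0$, if $Y_j$ vanishes at the point;
\item[(e)] $Y'=g(X,Y)$, with $\partial g/\partial Y$ invertible at the origin and $g$ in the class of functions under study.
\end{enumerate}
By Perron's lemma \cite{E}, a change (a) makes any finite set of monomials with rational exponents integral, and totally ordered by divisibility. We use this tacitly.

\section{The finiteness problem}

\subsection{Two-sided functions}

Let $\cT_\pm$ be the class of smooth functions with the following property. For every small enough vector $\eta$ with positive entries, the function is definable in $\R_{\mathcal G}$ on some polysector of direction $\theta\pm\eta$.

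These classes contain the analytic functions. They are stable under algebraic operations, derivatives, restriction to faces, substitutions and implicit functions in the $Y$-variables, and the changes (a)--(d). They also contain {\sl lateral Borel sums}. Namely, let $\hbar\ne1$ be a monomial whose argument at the point has standard part $\theta_0$, and let $F$ be summable in all directions $\theta_0\pm\varepsilon$ with $\varepsilon>0$ small. Then $F(\hbar,t(X,Y))\in\cT_\pm$ for any $t\in\cT_\pm$ with $t(0)=t_0$, by (O2).

If $f\in\cT_\pm$ and $\hat f=0$, then (O2) makes $f$ vanish on the radial lines of a rotated polysector, so $f=0$. We apply this on the faces as well. It follows that if a monomial divides $\hat f$, it divides $f$ in $\cT_\pm$.

An {\sl admissible action\/} is a function
\beq\label{ACT}
Z=A+\sum_iB_i\log X_i ,
\eeq
given with a monomial $\hbar_Z\ne1$, such that:
\begin{itemize}
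\item $\hbar_ZA$ and all $\hbar_ZB_i/X_i$ are analytic;
\item $B_i=0$ unless $X_i$ divides $\hbar_Z$;
\item $\Re Z\ge c/|\hbar_Z|$ on a polysector, for some $c>0$.
\end{itemize}
We fix two finite sets $\Gamma_\pm$ of admissible actions which satisfy, at the point,
\beq\label{SGN}
\Im Z\mbox{ is positive infinite for }Z\in\Gamma_+,\qquad
\Im Z\mbox{ is finite or negative for }Z\in\Gamma_- .
\eeq
These sets are pulled back under every change of chart. On a face we keep the restrictions of those $Z$ for which $\hbar_Z$ does not vanish there.

A formal expression of the shape (\ref{ACT}) is {\sl bounded\/} if $A$ and all $B_i/X_i$ are power series. A {\sl $\pm$exponential\/} is a function
\[
w=X^{-\mu}(\log X)^\kappa\,\e^{-L}\qquad(\mu,\kappa\mbox{ multi-indices}).
\]
Here $L$ has the shape (\ref{ACT}) with coefficients in $\cT_\pm[1/X]$, and $\hat L-\hat Z$ is bounded for some $Z\in\Gamma_\pm$. A statement holds {\sl in the bulk\/} if, for each $C$, it holds at those points of a small enough polysector where $|X_i|^C\le|X_j|$ for all $i,j$. In the bulk, exponentials are smaller than any monomial.

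Let $\cB_\pm$ be the class of smooth $f$ such that, on every face, $f$ and each of its derivatives can be written in the bulk as
\beq\label{REP}
H(X,Y,w_1,\dots,w_r),\qquad H\in\cT_\pm .
\eeq
The $w_j$ are $\pm$exponentials of that face, and they count as $Y$-variables of $H$. The function (\ref{REP}) has the same Taylor series as $H(X,Y,0)$. We call $f$ {\sl two-sided\/} if $f\in\cB_+\cap\cB_-$.

\begin{lemma}\label{L1}
The classes $\cB_\pm$ are stable under derivatives, analytic operations and the changes {\rm(a)--(e)}. They are stable under pull-back by an analytic map of charts which sends point to point and under which each old $X_i$ is a monomial times a unit. If $f\in\cB_\pm$ vanishes on $X_i=0$, then $f/X_i\in\cB_\pm$. If it vanishes there to infinite order, then $f\log X_i\in\cB_\pm$.
\end{lemma}

\begin{proof}
The changes (a)--(d) and the analytic maps send faces into faces and bulk into bulk. They turn exponentials into combinations of exponentials. The chain rule takes care of derivatives.

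For (e), write $Y'=H(X,Y,w)$ on a face, and let $\varphi(X,Y')\in\cT_\pm$ be the inverse of $H(X,\cdot,0)$. Let $X^\mu$ be a common denominator for the coefficients of the exponents $L$, and put $Y=\varphi+X^\mu\eta$. Each $w_j$ becomes an exponential $w_j^\circ$ of the new chart, times a $\cT_\pm$-function of $X,Y',\eta$ and the products $\eta\log X_i$. The equation for $Y$ takes the form
\[
\eta=\sum_jX^{-\mu}w_j^\circ\,K_j(X,Y',\eta,\eta\log X,w^\circ),\qquad K_j\in\cT_\pm .
\]
Together with its products by the $\log X_i$, this is a fixed point system for $(\eta,\eta\log X)$ whose small parameters are exponentials. The implicit function theorem in $\cT_\pm$ puts $Y$ and $w$ in the form (\ref{REP}).

For the last two assertions, smoothness is clear. On a face contained in $X_i=0$, the derivatives of $f/X_i$ are multiples of derivatives of $f$, and those of $f\log X_i$ vanish. On any other face, write $H=H(X,Y,0)+\sum w_jH_j$. The first term is divisible by the required power of $X_i$, or is zero, because its Taylor series is. The other terms absorb $1/X_i$ and $\log X_i$ into $w_j$.
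\end{proof}

\subsection{The main uniqueness property}

Let $\cV$ be the complex vector space spanned by 1 and the coefficients $A,B_i$ of all $Z\in\Gamma_+\cup\Gamma_-$. A chart is {\sl prepared\/} if it derives, through changes (a)--(e), from a reference chart in which:
\begin{enumerate}
\item[(P1)] each non-zero element of $\cV$ is a unit multiplied or divided by a monomial;
\item[(P2)] each $\hbar_Z$ is divisible by all $X_i$ with $\val X_i=O(\val\hbar_Z)$.
\end{enumerate}

\begin{lemma}\label{L2}
In a prepared chart, a two-sided function vanishes on every face on which its Taylor series vanishes. Hence, if a monomial divides $\hat f$, it divides $f$ with a two-sided quotient.
\end{lemma}

\begin{proof}
The second assertion follows from the first and Lemma~\ref{L1}. For the first, we work on the face. There $f=H_+(X,Y,w^+)=H_-(X,Y,w^-)$, and $H_\pm(X,Y,0)=0$. Expand $H_\pm$ in powers of $w^\pm$. Each term is $c\,\e^{-L}$ with $c\in\cT_\pm[1/X,\log X]$. Up to a bounded expression, $\hat L$ is a non-empty sum of elements of $\Gamma_\pm$. Call $L,L'$ {\sl equivalent\/} if
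\[
\hat L-\hat L'\in\C[[X,Y]]+\sum_i\Z\log X_i .
\]
Equivalent terms with the same sign can be merged into one.

\smallskip\noindent{\sl Terms of opposite signs are inequivalent.} Otherwise, let $A+\sum B_i\log X_i$ be the corresponding difference of sums of actions. On the face, $A$ and $(B_i-n_i)/X_i$ are power series for some integers $n_i$. By (P1), $A$ is finite at the point. Again by (P1), $B_i-n_i$ is divisible either by $X_i$, or by a reference variable which vanishes on the face. Such a variable divides none of the $\hbar_Z$ involved, so by (P2) it is smaller at the point than all their powers. If $B_i\ne0$, then $X_i$ divides one of these $\hbar_Z$; if $B_i=0$, then $n_i=0$. In all cases $(B_i-n_i)\log X_i$ is infinitesimal. So the difference has a finite imaginary part at the point, which contradicts (\ref{SGN}).

\smallskip
The identity $H_+-H_-=0$ thus reads
\beq\label{SUM}
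\sum_Lc_L\,\e^{-L}=0 ,
\eeq
where the $L$ are pairwise inequivalent and each term comes from one side only. It suffices to prove that all $\hat c_L$ vanish. Then all $c_L$ vanish, so $f=0$ in the bulk and hence everywhere.

\smallskip\noindent{\sl A test curve.} Choose positive numbers $k_i,l_j$ which are algebraically independent over the countable field generated by all the Taylor coefficients involved. Let $\Delta$ be the additive group they generate. We restrict (\ref{SUM}) to the curve
\[
X_i=\e^{\mi\theta_i}\tau^{k_i},\qquad Y_j=\tau^{l_j},
\]
where $\tau\to0$ with a small fixed argument. This curve lies in the bulk. On it $L\sim a_L(\tau)+b_L(\tau)\log\tau$, where $a_L,b_L$ are series with exponents in $\Delta$. Let $p_L$ be the finite sum of the terms with negative exponents. We choose $\arg\tau$ outside a countable set, so that distinct $p_L$ have distinct real parts.

If $p_L=p_{L'}$ and $b_L-b_{L'}$ is a constant in $\Delta$, then $L$ and $L'$ are equivalent. Indeed, by the choice of $k$ and $l$, the coefficients of the $\log X_i$ in $\hat L-\hat L'$ are integers. The remaining part contains no negative power of $\tau$. Up to a power series it comes from $\cV$, so by (P1) it is a power series.

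\smallskip\noindent{\sl The dominant terms.} Order the $\Re p_L$ by their growth as $\tau\to0$. They are sums of finitely many positive generators. By Dickson's lemma they are well ordered, and each arises from finitely many monomials in $w^\pm$. In particular the merging above involves only finite sums. Suppose that some $\hat c_L\ne0$, and let $p$ be the smallest corresponding $p_L$. The monomials in $w^\pm$ with a larger $p_L$ generate a finitely generated ideal, so their total contribution is $\e^{-p}O(\tau^\infty)$. Therefore the finite sum
\[
\sum_{p_L=p}c_L\,\e^{p-L}
\]
has a vanishing asymptotic expansion in complex powers of $\tau$ and powers of $\ell=\log\tau$. Separate the terms according to the class of $b_L(0)$ modulo $\Delta$, where $b_L(0)$ is the constant term of $b_L$. Let $b_L^>$ be the part of $b_L$ with positive exponents. We obtain a formal relation
\[
\sum_LP_L(\ell)\,\e^{-b_L^>\ell}=0 .
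\]
The $b_L^>$ in it are pairwise distinct, by the preceding paragraph. The $P_L$ are polynomials in $\ell$ whose coefficients are series in $\tau$. By the choice of $k$ and $l$, $P_L\ne0$ whenever $\hat c_L\ne0$. But these terms are generalized eigenvectors of $\partial/\partial\ell$ with distinct eigenvalues, so they are independent. This is a contradiction.
\end{proof}

\subsection{Uniformization at the point}

The next lemma adapts the weighted blow-up method of \cite{ATW}. We give the proof because our class is not known to be stable under arbitrary substitutions. Only the operations of Lemmas \ref{L1} and \ref{L2} are used.

\begin{lemma}\label{L3}
Let $f$ be analytic in any chart, or two-sided in a prepared chart. After finitely many changes {\rm(a)--(e)} within the same class, $f$ is zero or a monomial times a unit.
\end{lemma}

\begin{proof}
We use induction on the number $n$ of $Y$-variables. If (c) or (d) ever applies, then $n$ drops. So we may assume that, in every chart met, each $\val Y_j$ is a rational combination of the $\val X_i$. If $\hat f=0$, then $f=0$. Otherwise, by the lemmas of Dickson and Perron, we may divide by a monomial and assume that $f_0=f(0,Y)\not\equiv0$. If $f_0(0)\ne0$ we are done.

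\smallskip\noindent{\sl Weights.} We construct weights $\omega_1\ge\omega_2\ge\cdots\ge0$ for the $Y_j$, such that all monomials of $f_0$ have weight $\ge1$. Suppose that $Y_i$ and $\omega_i$ have been chosen for $i<j$. Let $\omega_j$ be the least common weight of $Y_j,\dots,Y_n$ which achieves this. If $\omega_j>0$, then after a linear change of $Y_j,\dots,Y_n$, the series $f_0$ contains a monomial $Y^\mu Y_j$ of weight 1 in the variables $Y_1,\dots,Y_j$. We replace $Y_j$ by $\partial^\mu f$. This is a change (e). It preserves the weight filtration, since $\omega_j$ is the smallest weight so far.

Let $\omega_1,\dots,\omega_k$ be the positive weights. In the final coordinates we have
\beq\label{CON}
Y_j=D_{j1}^{\mu_1}\cdots D_{jj}^{\mu_j}f,\qquad\omega\cdot\mu=1-\omega_j\qquad(j\le k),
\eeq
where $\mu$ depends on $j$. The $D_{ji}$ are the partial derivatives of stage $j$, so $D_{ji}$ annihilates $X$ and $Y_1,\dots,Y_{i-1}$.

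\smallskip\noindent{\sl Rescaling.} Consider the values $\val(Y_j)/\omega_j$ for $j\le k$, and the values $\val(X^\beta)/(1-\omega\cdot\mu)$ for the monomials $X^\beta Y^\mu$ of $\hat f$ with $\omega\cdot\mu<1$. They are positive, and by Dickson's lemma they have a minimum. Write this minimum as $\val u$, with $u$ a monomial. After a change (a), put
\[
Y_j=u^{\omega_j}\tilde Y_j,\qquad\tilde Y_j=c_j+Y_j'\qquad(j\le k),
\]
where $c_j$ is the standard part of $\tilde Y_j$. Then $u$ divides $\hat f$, hence $f$. The function $F=(f/u)|_{X=0}$ is the part of weight 1 of $f_0$, plus the terms of smaller weight which attain the minimum. So $F\not\equiv0$, and
\beq\label{ALT}
\mbox{either }c\ne0,\quad\mbox{or $F$ contains a monomial of weight }<1 .
\eeq
The vector fields $u^{\omega_i}D_{ji}$ remain regular in the new chart. Thus (\ref{CON}) holds for $\tilde Y_j$ and $F$, with the restrictions of these fields to $X=0$.

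\smallskip\noindent{\sl Progress.} If $f/u$ is not a unit, repeat the construction for it. This gives new coordinates and weights $\omega'$. We claim that $\omega'>\omega$ in the lexicographic order.

Suppose not. We show by induction on $j\le k$ that $\omega_j'=\omega_j$, and that $\tilde Y_j$ can serve as the $j$-th new coordinate on $X=0$ without altering the new filtration. Grant this below $j$. Then $\omega_j'\le\omega_j$, and the $i$-th field in (\ref{CON}) lowers the new weights by at most $\omega_i$. So $\tilde Y_j$ has new weight $\ge\omega_j$, and in particular $c_j=0$. Its differential is independent of those of $\tilde Y_1,\dots,\tilde Y_{j-1}$. Hence $\tilde Y_j$ contains linearly a new coordinate of index $\ge j$. That coordinate must have weight $\omega_j$, and it can be exchanged for $\tilde Y_j$. This completes the induction. We conclude that $c=0$ and $\omega'=\omega$, and that $F$ has weight $\ge1$. This contradicts (\ref{ALT}).

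Finally, $\omega_j$ has the form $(1-\sum_{i<j}\mu_i\omega_i)/d$ with $d$ a positive integer, or is zero. For given $\omega_1,\dots,\omega_{j-1}$, such numbers contain no infinite increasing sequence. So the process stops.
\end{proof}

The conclusion of Lemma~\ref{L3} survives further changes, so the lemma applies to finitely many functions at once.

\subsection{Exponential equations}

Let $\xi\in{}^*\C^d$. A holomorphic germ at $\xi$ is {\sl computable\/} if it is a component of the local solution $z(\xi)$ of a finite system of equations in $(\xi,z)$, whose Jacobian has full rank in $z$. Each equation must be of one of three kinds:
\begin{itemize}
\item a polynomial equation with standard coefficients;
\item $z_k=g(z_{l_1},z_{l_2},\dots)$, where the arguments form the point of a chart, and $g$ is two-sided in that chart for some sets $\Gamma_\pm$;
\item $z_k=\exp z_l$, where $\Im z_l$ is finite.
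\end{itemize}
Computable germs are stable under field operations, roots, logarithms, composition, derivatives and regular implicit functions.

The valuation count in the next proof follows Wilkie's treatment of the real exponential \cite{W96}.

\begin{lemma}\label{L4}
An isolated common zero of finitely many computable germs is a standard point.
\end{lemma}

\begin{proof}
We get an isolated solution $z$ of a system of the three kinds, where $z$ now includes $\xi$. Suppose that it is not standard. Among the exponential equations, select $e_i=\exp z_i$ for $1\le i\le s$, with $z_1,\dots,z_s$ a maximal family which is $\Q$-independent modulo finite numbers. For any other equation $e'=\exp z'$, some combination $y=Mz'-\sum n_iz_i$ with $M\ge1$ is finite. We adjoin $y$ as an unknown, and replace this equation by the locally equivalent one $e'^M=\e^y\prod e_i^{n_i}$. Here $\e^y$ is an analytic germ. So only $s$ exponential equations remain.

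Start from the chart with no $X$-variable, whose coordinates are $z_k$ minus its standard part for finite $z_k$, and $1/z_k$ for infinite $z_k$. Apply the analytic case of Lemma~\ref{L3}. We may assume that these $1/z_k$, and the $X$-arguments of all the $g$, are monomials times units. By Lemma~\ref{L1}, all the $g$ are now two-sided in one chart, for the unions of their sets $\Gamma_\pm$.

Next we prepare this chart. The space $\cV$ has a basis whose elements either vanish at the point or have distinct valuations there. Applying Lemma~\ref{L3} to this basis and ordering the resulting monomials, together with 1, gives (P1). For (P2), put
\[
X_i'^M=X_i\prod_kX_k^{-\delta},
\]
where the product runs over the $k$ with $\val X_k=O(\val X_i)$. For a small rational $\delta>0$ and a suitable integer $M$, this is a change (a). After it, $X_i$ is divisible by all these $X_k'$.

After clearing monomial denominators, the non-exponential equations are two-sided functions which vanish at the point. By Lemma~\ref{L3} we can make them vanish identically. We claim that the chart can then be taken of dimension $>s$. For $s=0$ this holds because $z$ is not standard.

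Let $s>0$. The $\val e_i$ are $\Q$-independent, since a rational combination of the $z_i$ with a finite real part is finite. The $\Q$-span of the $z_i$ carries finitely many valuations, so it contains an infinite element $y$ of least order of magnitude. Suppose that $\val y$ depended on the $\val e_i$. Then $\log|y|$ would differ by a finite amount from an element of that span, which would be infinite and of smaller order than $y$. So the $s+1$ valuations $\val y,\val e_1,\dots,\val e_s$ are independent. By Lemma~\ref{L3} we can arrange that all are valuations of Laurent monomials. This proves the claim.

In a chart of dimension $>s$, the $s$ remaining holomorphic equations have no isolated solution. The chart maps into $z$-space, injectively near the point. Hence $z$ is not isolated.
\end{proof}

\section{Explicit formulae for the recessive solutions}

We now show that $J$ is computable at every nonstandard point. The computation is a recursive and exact version of the comparison between coupled and uncoupled problems in \cite{V}.

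\subsection{Reduction at a multiple turning point}

The classical normal form below is in \cite{HM}. Its quantum counterpart is a summable form of the uniform simplification of Sibuya \cite{S74} and of the transformation theory of \cite{AKT}. We write $P_a(z)=z^m+\sum_{j\le m-2}a_jz^j$.

\begin{lemma}\label{L5}
Let $P_0$ have a zero of order $m\ge1$ at $q=0$. Let $I$ be an open interval of directions in which the $m+2$ rays issued from $0$ meet no other zero. For $(q,P)$ near $(0,P_0)$, with $\deg P=\deg P_0$, there are holomorphic functions $z(q,P)$ and $\alpha(P)$ such that $P\,\d q^2=P_\alpha(z)\,\d z^2$ and $z'\ne0$. There are also functions
\[
a(P,\hbar)=\alpha+O(\hbar^2),\qquad G_0(q,P,\hbar)=1+O(\hbar),\qquad G_1(q,P,\hbar)=O(\hbar),
\]
summable in the directions of $I$, such that
\beq\label{GAU}
\psi=z'^{-1/2}\bigl(G_0\,\phi(z)+G_1\,\hbar\phi'(z)\bigr)
\eeq
maps the solutions of $\hbar^2\phi''=P_a\phi$ onto those of $\hbar^2\psi''=P\psi$. This map matches the solutions which are recessive along corresponding rays.
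\end{lemma}

\begin{proof}
After dilating $q$ and $\hbar$, we may assume that $P_0$ is as close as we wish to $q^m$, on as large a disc as we wish. Consider the map $(z,\alpha)\mapsto P_\alpha(z)z'^2$, on functions $z$ with a bounded derivative. Its differential at $(q,0)$ is
\beq\label{LIN}
(\chi,b)\mapsto2q^m\chi'+mq^{m-1}\chi+b(q),\qquad\deg b\le m-2 .
\eeq
This is an isomorphism onto the bounded holomorphic functions, so the inverse function theorem gives $z$ and $\alpha$. Write $P=P_1P_2$, where $P_1$ is the monic factor with the $m$ small zeros. The same construction applies to the whole family $P^s=P_1(q)P_2(sq)$, $0\le s\le1$. For $s=0$, the coordinate $z$ is affine and the equation is the model with $a=\alpha$. From now on we regard solutions as $(-\frac12)$-forms in the variable $z$.

Fix $\theta\in I$ and a small $\delta$ with $\theta\pm2\delta\in I$. Let $\hbar$ lie in the sector $\Sigma=\{|\arg\hbar-\theta|\le\pi/2+\delta\}$. Let $S\approx2z^{(m+2)/2}/(m+2)$ be a primitive of $P_\alpha^{1/2}$, continued along the annulus $1\le|z|\le R$, with $R$ large. The solution for $P^s$ which is recessive along the $k$-th ray can be normalized so that
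\beq\label{WED}
\psi_k=P_\alpha^{-1/4}\,\e^{-(-1)^kS/\hbar}\,(1+O(\hbar))\qquad\mbox{for }|\arg(S/\hbar)-k\pi|\le\pi .
\eeq
Indeed, each point of this wedge can be joined to the $k$-th ray of direction $\theta$ or $\theta\pm2\delta$, inside the large disc, by a path on which $(-1)^k\Re(S/\hbar)$ increases. The rays of $P_0^s$ are dilates of those of $P_0$. So the Liouville--Green bounds are uniform in $s$, $P$ and $\hbar$. For $a=\alpha+\hbar b$, the model solution $\phi_k$ obeys (\ref{WED}) with $S/\hbar$ replaced by $S/\hbar+\frac12\int_1^zb\,P_\alpha^{-1/2}\d z$.

\smallskip\noindent{\sl A priori bound.} A {\sl matching\/} is a pair $(b,g)$, where $g$ is a linear map between the solution spaces which preserves Wronskians and satisfies $g\phi_k=c_k\psi_k$ for all $k$. Put
\[
u=(b,\log c_0),\qquad I_u=\log c_0+{\textstyle\frac12}\int_1^zb\,P_\alpha^{-1/2}\d z ,
\]
and suppose that $|u|\le\eta$, a small constant. Write $g\phi=G_0\phi+G_1\hbar\phi'$, where $G_0,G_1$ are holomorphic in the disc. Comparing Wronskians gives $c_kc_{k+1}=1+O(\hbar)$. Each point of the unit circle lies in two consecutive wedges. So on that circle, cut at $z=1$,
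\beq\label{SINH}
G_0=\cosh I_u+O(\hbar),\qquad G_1=-P_\alpha^{-1/2}\sinh I_u+O(\hbar).
\eeq
If $z^{-m/2}I_u$ were the boundary value of a holomorphic function $\chi$, then differentiation and the injectivity of (\ref{LIN}) would give $u=0$. Hence, for small $\alpha$ and $\eta$, the function $P_\alpha^{-1/2}\sinh I_u$ is at uniform distance $\ge c|u|$ from all such boundary values. Since $G_1$ is one of them, $u=O(\hbar)$. By the maximum principle, $G_0-1$ and $G_1$ are $O(\hbar)$ in the unit disc.

\smallskip\noindent{\sl Stability.} Now compare two models, with parameters $b$ and $b'$. Suppose that $g$ matches their recessive solutions up to an error $\epsilon$ on the unit disc, and that $u=(b-b',\log c_0)$ is small. Up to $O(\epsilon\,\e^{C/|\hbar|})$, with $C$ independent of $R$, the same computation gives expressions for $G_0-1$ and $G_1$ which are holomorphic in $u$ and vanish at $u=0$. By Schwarz's lemma, their errors in (\ref{SINH}) are $O(\hbar|u|)$. Therefore
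\beq\label{STA}
u,\quad G_0-1,\quad G_1\ =\ O(\epsilon\,\e^{C/|\hbar|}).
\eeq

\smallskip\noindent{\sl Existence.} With $\epsilon=0$, eq.(\ref{STA}) shows that the map sending $(b,g)$ to the $m+2$ lines $\C\,g\phi_k$ is locally injective. Its source and its target $({\mathbb P}^1)^{m+2}$ have the same dimension, so it is locally biholomorphic. The trivial matching at $s=0$ can thus be continued in $s$. The a priori bound keeps it in a compact set, so it continues up to $s=1$. The result is holomorphic in $(P,\hbar)$. By (\ref{STA}), it does not depend on $\theta\in I$.

\smallskip\noindent{\sl Summability.} When $\hbar$ and $-\hbar$ both lie in $\Sigma$, we have two matchings for the same equation. Their two families $\psi_k$ satisfy (\ref{WED}) in the same wedges, up to a shift of $k$. Evaluate the Wronskian of corresponding members at $|z|=R$, where both are small. This shows that they are proportional on the unit disc up to $\epsilon=\e^{-M/|\hbar|}$, and $M>C$ if $R$ is large. By (\ref{STA}), the values of $(a,G_0,\hbar G_1)$ at $\hbar$ and at $-\hbar$ are exponentially close. Now (W5) applies to the covering by $\Sigma$ and $-\Sigma$.
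\end{proof}

\subsection{Clusters and action integrals}

Fix $Q\in{}^*\cU$. The {\sl base points\/} are the origin, the zeros of $Q$, and finitely many auxiliary points to be chosen in Sec.~4.5. They are distinct, and we treat all but the origin as independent variables.

The edges $d_j$ of a shortest spanning tree of the base points are linear coordinates. Any difference of base points is a signed sum of edges no longer than itself. Split the lattice of Laurent monomials in the $d_j$ into the kernel of $\val$ and a complement. Write a basis of the kernel as $c_j+Y_j$, and take the $X_i$ from the complement. In this chart, every difference of base points is a Laurent monomial times an analytic unit. The coordinates are computable, and the chart covers a full neighborhood of the configuration.

A {\sl cluster\/} is a set of base points whose diameter is infinitesimal relative to its distance from the other base points. The clusters form a tree, whose leaves are the single points. Let $K$ be a cluster with at least two points. Take one of them as the origin, and a Laurent monomial of the order of its diameter as the unit of length. Eq.(\ref{SE}) becomes $\hbar_K^2\Psi''=P_K\Psi$. Here $\hbar_K$ is a Laurent monomial, and $P_K$ has analytic coefficients and a non-zero limit at the origin of the chart. The flat distance between points in different children of $K$ is of order $1/|\hbar_K|$. We call $K$ {\sl large\/} if $\hbar_K$ is infinitesimal.

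Let $C$ be a child of a large cluster $K$, containing $m\ge1$ zeros. Let $t_C$ be the larger of two monomials: the ratio of the units of length of $C$ and $K$ (omitted if $C$ is a single point), and $\hbar_K^{2/(m+2)}$. Every variable occurring in $t_C$ divides $\hbar_K$.

The {\sl wavelength\/} at a base point $x$ is the Laurent monomial $r$ for which $r^2Q(x+rs)$ has a finite non-zero limit $Q_x(s)$. The points $x+rs$ with $s$ finite are said to be {\sl near\/} $x$; they are the points at a finite flat distance from $x$. Such a point is {\sl regular\/} if $s$ is standard and $Q_x(s)\ne0$.

Consider a path between base points, or regular points near them. Let it consist of finitely many straight segments, and of arcs which are standard at one of the above scales. A straight segment turns through a finite angle around each cluster. So the path is homotopic to a chain of standard arcs and of radial crossings of the annuli which separate clusters from their parents. In such an annulus $t\lesssim|q|\lesssim1$, surrounding $m$ zeros,
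\[
\Pi\,\d q=\hbar^{-1}q^{m/2}F(q,t/q,X,Y)\,\d q ,
\]
where $F$ is a convergent series. Termwise integration gives $\hbar^{-1}$ times a convergent series, plus $\hbar^{-1}t^{(m+2)/2}\log t$ times another one if $m\ge2$ is even. This proves the first of the following two facts.

\medskip\noindent(A1) The action along the path has the shape (\ref{ACT}), and its coefficients are analytic up to monomial denominators. In particular it is computable.

\medskip\noindent(A2) Let the path join regular points near two base points whose smallest common cluster $K$ is large. Suppose that its length is $O(1/|\hbar_K|)$, that its flat distance from the zeros is not infinitesimal, and that its action $Z$ satisfies $\Re Z\ge c/|\hbar_K|$ at the point, with $c>0$ standard. Then $Z$ is admissible, with $\hbar_Z=\hbar_K$.

\medskip\noindent
For (A2), note that the path only enters annuli inside $K$, and only down to radii $t$ whose variables divide $\hbar_K$. Also $\hbar_KZ$ is continuous at the origin, so the lower bound extends to a polysector.

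\subsection{Lateral sums: recursive evaluation}

By (W1), only finitely many straight segments join base points, whether for $Q$ or for the limits of the $P_K\,\d q^2/\hbar_K^2$. Choose a small standard $\varepsilon>0$ such that none of their directions, modulo $\pi$, has its standard part in $[-2\varepsilon,2\varepsilon]\setminus\{0\}$. This gives the {\sl cone property\/}: each ray of direction $\pm\varepsilon$ issued from a base point is the axis of a flat cone of half-angle $\varepsilon/2$ which contains no other base point.

At the scale of a large cluster $K$, write the formal WKB solutions as $\Omega^{-1/2}\exp(\mp\int\Omega\,\d q)$. Here $\Omega-\Pi$ is a series in the odd positive powers of $\hbar_K$.

\begin{lemma}\label{L6}
Let $p$ be a regular point near $x$. Suppose that a ray of direction $\pm\varepsilon$ from $p$, and its limit for $Q_x$, avoid the zeros. Then the solution carried by this ray is
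\beq\label{LAT}
\Psi_p(x+rs)=r^{1/2}\,\e^{\Lambda}\,h(s),\qquad\Lambda=\sum_{C\ni x}n_C\,\nu_C^\pm\log t_C ,
\eeq
with the following properties.
\begin{enumerate}
\item[(i)] For standard $s$, both $h(s)$ and $h'(s)$ belong to $\cT_\pm$. At the origin of the chart, $h$ is a non-zero solution of $h''=Q_xh$, recessive along the limit ray.
\item[(ii)] The signs $n_C$ depend only on $C$ and on the end of the ray.
\item[(iii)] Let $K$ be the parent of $C$. Then $\nu_C^\pm\in\hbar_K\cT_\pm$. It vanishes if $C$ contains an odd number of zeros. Otherwise, uniformly on a polysector,
\beq\label{NU}
2\pi\mi\,\nu_C^\pm=\oint_C(\Pi-\Omega)\,\d q+O(\hbar_K^\infty).
\eeq
\end{enumerate}
\end{lemma}

Here and below, identities found at the point extend to a polysector, the ends being kept fixed and the actions being continued analytically.

\begin{proof}
We descend through the clusters containing $x$. If none is large, (W3) suffices. At a large cluster $K$ we have a canonical solution $\Phi$ of an equation
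\[
\hbar^2\Phi''=\tilde P\,\Phi,\qquad\tilde P=P+\hbar^2R .
\]
Both polynomials are monic, and $R$ has coefficients in $\cT_\pm$. The polynomial $P$ has analytic coefficients. The differential $P\,\d q^2/\hbar^2$ is the original one, written in an analytic coordinate around $K$. At the top of the tree $R=0$.

The limit of the ray at this scale starts from the child $C$ containing $x$. By the choice of $\varepsilon$, it runs to infinity. If $C$ contains no zero, then (W4) expresses $\Phi$ on a standard disc around $x$ as $\hbar^{1/2}\e^{-S}$ times a unit of $\cT_\pm$. We may take $S$ to be the action of $P/\hbar^2$, since replacing $\tilde P$ by $P$ changes it by an element of $\hbar\cT_\pm$. This ends the descent.

Otherwise, apply Lemma~\ref{L5} to $\tilde P$ at $C$. It gives $a=\alpha+\hbar^2a'$, where $\alpha=\alpha(P)$ and $a'\in\cT_\pm$. Then $\Phi$ is a constant times the image under (\ref{GAU}) of a canonical model solution $\phi$. To find the constant, use (W4) on both sides, at a standard point $q_1$ of the limit ray close to $C$. This is legitimate because the rays from $q_1$ with directions between $0$ and $\pm2\varepsilon$ stay in a zero-free cone. The constant is a unit of $\cT_\pm$, times the exponential of the difference between the actions of $P_\alpha/\hbar^2$ and $P/\hbar^2$ at $q_1$.

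Now put $z=t_C\tilde z$ and $\tilde\hbar=\hbar\,t_C^{-(m+2)/2}$. The rescaled model has the same form as before, because $\hbar^2t_C^{j-m}=\tilde\hbar^2t_C^{j+2}$. The evaluation point has moved by $O(\hbar^2)$, which is an infinitesimal multiple of the wavelength. The ray leaves the scale of $C$ in the sector in which it enters the scale of $K$. Indeed, in between, $z^{(m+2)/2}$ is a flat coordinate up to a constant factor and an infinitesimal relative error.

Let $\beta(a)$ be the coefficient of $1/z$ in $P_a^{1/2}$, for the branch used along the ray. The rescaling multiplies the canonical solution by $t_C^{1/2-\beta(a)/\hbar}$. It adds $(\beta(\alpha)/\hbar)\log t_C$ to the classical action. The classical actions of the successive steps add up to the action at $p$, which the normalization (\ref{WKB}) removes. What remains from this step is
\[
t_C^{1/2}\exp\Bigl(\frac{\beta(\alpha)-\beta(a)}{\hbar}\log t_C\Bigr).
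\]
This defines $\nu_C^\pm$, and $n_C$ is the sign of the branch. By (W1), the end determines the ray at each level, which gives (ii).

If $C$ is large we continue. If not, then $\tilde\hbar=1$ and (W3) ends the descent. On the scale of the wavelength, each operator (\ref{GAU}) tends to a non-zero constant, because $G_1\to0$ and the wavelength is at least of order $\hbar$. This gives (\ref{LAT}) and (i).

Finally, on a circle around $C$, each transformation (\ref{GAU}) multiplies the ratio of the two formal solutions by a single-valued factor close to 1. So it preserves $\oint\Omega\,\d q$ to all orders. For the model, this period is exactly $2\pi\mi\beta(a)/\hbar$, since the higher terms are $O(z^{-2})$ at infinity. Also $\oint\Pi\,\d q=2\pi\mi\beta(\alpha)/\hbar$. This proves (\ref{NU}).
\end{proof}

\subsection{Horizontal rays: two expansions}

A horizontal ray from $p$ is {\sl clear\/} if, for every finite $M$, the flat half-strip
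\[
\Re\zeta>-1,\qquad-1<\Im\zeta<M,\qquad\zeta=\int_p\Pi\,\d q,
\]
contains no zero. So a clear ray may pass at a finite distance from zeros lying below it, but not from zeros lying above it. This asymmetry is the source of (\ref{SGN}). The calculation below is a form of the connection formula of \cite{V83}.

\begin{lemma}\label{L7}
Let a clear ray start from a regular point $p$ near $x$. For suitable $\Gamma_\pm$, and for each sign,
\beq\label{CLE}
\Psi_p(x+rs)=r^{1/2}\exp\Bigl(\sum_Cn_C^\pm\,\nu_C^\pm\log t_C\Bigr)\,h^\pm(s),\qquad n_C^\pm\in\Z .
\eeq
For standard $s$, both $h^\pm(s)$ and its derivative lie in $\cB_\pm$. At the origin, $h^\pm$ is a non-zero solution which is recessive along the limit ray.
\end{lemma}

\begin{proof}
Fix the sign. Parametrize the ray as $p(\sigma)$ by its action, and draw the line of direction $\pm\varepsilon$ through each $p(\sigma)$. By (W1), this line hits a zero for only finitely many $\sigma$. Such a zero has the position $\sigma+u\e^{\pm\mi\varepsilon}$. We say that it lies {\sl ahead\/} if $u>0$, and {\sl behind\/} if $u<0$. Collect these values of $\sigma$ into groups at finite mutual distances, numbered $0,1,\dots,n$. Group 0 consists of the finite values. It may be empty, and we attach to it $x_0=x$ and $\sigma_0=u_0=0$.

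The zeros of a group $l\ge1$ are near one another, and they lie all ahead or all behind. To see this, suppose first that one of them has infinite $u$. Take the one with the largest $|u|$. The other lines of the group run inside its cone until they come near it, and they stay inside that cone in the opposite direction. This proves the claim in that case. If every $u$ is finite, then clearness forces all these zeros to lie below the ray. We choose one zero $x_l$ in the group, with parameters $\sigma_l,u_l$.

Between groups $l$ and $l+1$ the lines have fixed ends. They define a forward recessive solution $f_l$ and a backward one $g_l$. At a large standard distance from either group, the lines pass near $x_l$ or $x_{l+1}$. There Lemma~\ref{L6} represents $(f_l,g_l)$ by a {\sl local frame}, that is, a pair of functions $r^{1/2}h$. The limit lines sweep out a half-plane, so their two ends are adjacent. Hence the Wronskian of each local frame is a unit.

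The two local frames at $x_l$ are therefore related by an invertible matrix over $\cT_\pm$. This matrix is triangular, because $g_l$ is proportional to $g_{l-1}$ if the group lies ahead, and $f_l$ is proportional to $f_{l-1}$ if it lies behind. The frames of $(f_l,g_l)$ at $x_l$ and at $x_{l+1}$ are related by a diagonal matrix. Its entries are exponentials of actions and of differences of the terms $\Lambda$ in (\ref{LAT}).

Beyond the last group, the sector between the ray and the forward lines is free of zeros. So $\Psi_p$ is proportional to $f_n$, and their normalizations differ by the action from $p$. Multiplying out the matrices gives (\ref{CLE}), with
\beq\label{EXP}
h^\pm=(U+T_1)\,h_f+T_2\,h_g .
\eeq
Here $(h_f,h_g)$ is the local frame of $(f_0,g_0)$ at $x$, and $U$ is a unit of $\cT_\pm$. The terms $T_1,T_2$ are polynomials over $\cT_\pm$, without constant terms, in the quantities
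\[
w_{ll'}=\exp(-2Z_{ll'}+\Lambda_{ll'}),\qquad l<l',\quad l'\mbox{ ahead},\quad l\mbox{ behind or }l=0 .
\]
Each term of $T_2$ contains some $w_{0l'}$. The action $Z_{ll'}$ is taken from near $x_l$ to near $x_{l'}$, along a line, then the ray, then another line. Thus
\beq\label{ZLL}
Z_{ll'}=(\sigma_{l'}-\sigma_l)+(u_{l'}-u_l)\,\e^{\pm\mi\varepsilon}+\mbox{finite},\qquad u_{l'}>0\ge u_l .
\eeq

Let $K$ be the smallest cluster containing $x_l$ and $x_{l'}$. By (\ref{ZLL}) and (W1), the length of this path and $\Re Z_{ll'}$ are both of order $1/|\hbar_K|$. So $2Z_{ll'}$ is admissible, by (A2). For the lower sign, (\ref{ZLL}) shows that $\Im Z_{ll'}$ is finite or negative. For the upper sign, clearness makes $u_{l'}$ infinite, so $\Im Z_{ll'}$ is positive infinite. This is (\ref{SGN}).

It remains to examine $\Lambda_{ll'}$. It is a signed sum of differences between the terms $\Lambda$ of one solution at $x_j$ and at $x_{j+1}$, for $l\le j<l'$. All these points belong to $K$. Otherwise some $|u_j|$ would be infinitely larger than $|Z_{ll'}|$, and $x_l$ would lie in the cone of $x_j$. By Lemma~\ref{L6}(ii), the contributions of the clusters $C\supset K$ therefore cancel. So $\Lambda_{ll'}$ is a bounded expression, and it contains $\log X_i$ only when $X_i$ divides $\hbar_K$.

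Consequently $w_{ll'}$ is smooth, and it vanishes to infinite order where $\hbar_K=0$. On any other face its derivatives are combinations of $\pm$exponentials. Hence $w_{ll'}\in\cB_\pm$.
\end{proof}

\subsection{Removal of the anomalies}

The logarithmic prefactor in (\ref{CLE}) depends on the sign. To remove this dependence we need two-sided versions of the $\nu_C^\pm$.

\begin{lemma}\label{L8}
The auxiliary base points can be chosen as computable functions of the zeros of $Q$ and of their conjugates, so that the following holds. For each $C$ with parent $K$, there is a two-sided function $\nu_C$ with $\nu_C-\nu_C^\pm=O(\hbar_K^\infty)$ on a polysector.
\end{lemma}

\begin{proof}
We may assume that $C$ contains an even number of zeros. Surround $C$ by a small polygon which is standard at the scale of $K$. Choose its sides short, and transversal to the horizontal lines of the limit differential. Its vertices can be taken as standard affine combinations of two of the original base points.

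Mark the vertices, and the finitely many points of the sides whose horizontal line hits a zero. Discard repetitions at a finite flat distance, keeping the vertices. Then add the midpoints between consecutive marks. These are the auxiliary points; if one of them is the origin, we use the origin. They create no new cluster containing zeros.

The real parameter of a non-vertex mark on its side solves an equation $Z=\bar Z$, where $Z$ is the action from the mark to a zero. This equation is regular, by transversality. By (A1) it is computable in that parameter, the zeros and their conjugates. So the auxiliary points are computable.

Consider an arc from a mark $x$ to a neighboring midpoint $x'$. Choose the branch of $\Pi$ for which $\Im\int\Pi\,\d q$ increases from $x$ to $x'$. The horizontal rays issued from this arc are clear, once they start at a large standard flat distance from $x$. They all have the same end. So one solution $\Psi$ is described by Lemma~\ref{L7} both near $x$ and near $x'$. Near each of these points there is also a clear ray for the opposite branch, obtained by a finite displacement. Let $\tilde\Psi$ be its solution, put $\Xi=\Psi^2(\tilde\Psi'/\tilde\Psi-\Psi'/\Psi)$, and set
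\[
\rho=\frac{\Xi(x')}{\Xi(x)}\,\exp\Bigl(2\int_x^{x'}\Pi\,\d q\Bigr).
\]
Here $Q_x$ and $Q_{x'}$ are constants, so the limits of the functions $h^\pm$ are pure exponentials. By Lemma~\ref{L7}, for each sign, $\rho$ is a unit of $\cB_\pm$ times $\exp\sum b_i^\pm\log X_i$, with $b_i^\pm\in X_i\cT_\pm$.

We now expand $\rho$. At $x$ and $x'$, the coefficient $T_2$ in (\ref{EXP}) is $O(\e^{-c/|\hbar_K|})$. By the proof of Lemma~\ref{L6}, the solutions $f_0$ and $g_0$ have their WKB forms on standard discs around these points. So $\Psi'/\Psi=-\Pi\,(1+o(1))$ on smaller discs. Decompose $\Psi$ in a Liouville--Green basis with complete expansions near the side. The ratio of the second component to the first is $o(1)$ on both discs, hence exponentially small at their centers. The same argument applies to $\tilde\Psi$. Therefore, uniformly on a polysector,
\[
\log\rho=2\int_x^{x'}(\Pi-\Omega)\,\d q+O(\hbar_K^\infty).
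\]
This expansion contains no logarithms. Comparison along monomial curves gives $\hat b_i^\pm=0$, hence $b_i^\pm=0$. So $\log\rho$ is two-sided. Sum $(4\pi\mi)^{-1}\log\rho$ over the arcs, with the signs dictated by the orientations and the branches. By (\ref{NU}), this sum is the required $\nu_C$.
\end{proof}

Write the exponent in (\ref{CLE}) as $\sum b_i^\pm\log X_i$. Choose $s$ such that $h^\pm(s)$ are units. Then $\sum(b_i^+-b_i^-)\log X_i$ is smooth, so $\hat b_i^+=\hat b_i^-$. Define $b_i$ by replacing each $\nu_C^+$ by $\nu_C$ in $b_i^+$. The same combination of the $\nu_C^-$ has the Taylor series of $b_i^-$, and so it equals $b_i^-$.

If $\nu_C$ occurs in $b_i$, then $X_i$ divides $t_C$, and hence divides $\hbar_K$. By Lemma~\ref{L8}, both differences $b_i-b_i^\pm$ thus vanish to infinite order on $X_i=0$. By Lemma~\ref{L1}, $(b_i^\pm-b_i)\log X_i\in\cB_\pm$. We obtain the main formula of this Section. For every clear ray,
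\beq\label{MAIN}
\Psi_p(x+rs)=r^{1/2}\exp\Bigl(\sum_ib_i\log X_i\Bigr)\,h(s),\qquad b_i,\ h(s),\ h'(s)\ \mbox{ two-sided}.
\eeq
The exponent is infinitesimal. In particular, $\Psi_p(x)$ and $\Psi_p'(x)$ are computable.

\subsection{Proof of Theorem \ref{T1}}

The horizontal ray from the origin need not be clear. Let $x_0=0,x_1,\dots,x_n$ represent the successive places where it passes near the origin or near a zero. These places are at infinite flat distances from one another. Between two of them, the ray has zero-free flat neighborhoods of every finite width.

Take a point midway between $x_l$ and $x_{l+1}$, and displace it vertically. For a large standard $M$, the horizontal lines at all finite heights $\ge M$ or $\le-M$ miss the zeros. The line at height $M+2$, oriented forward, is then clear from each of its points. The same holds for the line at height $-M-2$, oriented backward. Both lines pass near $x_l$ and near $x_{l+1}$. After infinitesimal displacements, (\ref{MAIN}) describes their two solutions at both places.

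These solutions are independent. Indeed, in the limit at $x_l$ the two lines have the same forward end, and the lower one bounds a zero-free half-plane, so its backward end is adjacent to that end. The normalizations near $x_l$ and near $x_{l+1}$ differ by factors $\e^{\pm Z}$, where $Z$ is an action with {\sl finite imaginary part}. By (A1) these factors are computable. Hence the matrix which transports Cauchy data from $x_{l+1}$ to $x_l$ is computable.

Beyond $x_n$, the same upward displacement gives a clear ray with the same end as the original one. Its solution differs from $\Psi_0$ by one more factor $\e^{-Z}$ of this kind. Transporting back to the origin shows that $J$ is computable in the base points. By Lemma~\ref{L8} it is computable in the zeros of $Q$ and their conjugates. The same is true of $\bar J$, which is $J$ evaluated at the conjugate polynomial.

Now parametrize each piece of $\cU$ in (W2) by $\R^{2N}$, writing the strip actions as $\xi_j+\mi\exp\xi_{N+j}$. The real and imaginary parts of $J$, of $Q(0)^{1/4}$ and of the coefficients of $Q$ become real analytic functions on $\R^{2N}$. By (A1) and the implicit function theorem, the zeros and their conjugates are computable functions of $\xi$. So the complexifications of all these functions are computable at every point of ${}^*\R^{2N}$. This also holds for $\exp$, and for the functions $f(\xi_1/\sqrt{1+\xi_1^2},\dots)$ with $f$ analytic near the closed unit cube.

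Let $({\mathcal F}_n)$ be the smallest family which contains all these functions, for all $N$, and has the stability properties in (O1). Its members are computable at every real nonstandard point. If a map in $({\mathcal F}_n)^n$ had infinitely many regular zeros, it would have a regular zero which is not standard. Such a zero is isolated in ${}^*\C^n$, contrary to Lemma~\ref{L4}. By (O1), the family generates an o-minimal structure $\R_{\rm WKB}$. It contains $\R_{\rm an,exp}$ and defines the graph of $J$. \qed

\section{Tame behavior of spectral functions}

From here on, ``definable'' refers to $\R_{\rm WKB}$.

\subsection{Transfer matrices and eigenvalues}

Let $Q$ be complex of degree $\le N$, and let $a,b\in\C$. Let $T(Q;a,b)$ be the matrix which transports Cauchy data from $a$ to $b$. We measure the oscillation along the Euclidean segment $[a,b]$ by
\[
{\mathcal A}(Q;a,b)=\int_a^b|\Im(\Pi\,\d q)| .
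\]
This function is continuous, and it is definable by (O3).

\begin{lemma}\label{L9}
For every $M$, the matrix $T$ is definable on the set $\{{\mathcal A}<M\}$.
\end{lemma}

\begin{proof}
After a translation and a dilation, $J$ gives the Cauchy data of $\Psi_p$ at $p$, for both branches of $\Pi$. Put these in the columns of a matrix $Y(p)$. For a dense set of $(Q,a,b)$, the matrix $Y(p)$ is defined at all but finitely many $p\in[a,b]$. We may also assume that it is invertible. Indeed, the Wronskian of two solutions with different ends is not identically zero in $Q$, as the case $Q=q^N$ shows. This dense set is definable. By o-minimality, the number of exceptional points $p$ is uniformly bounded on it.

Between two exceptional points the ends are constant. So there
\beq\label{TRF}
T(Q;p,p')=Y(p')\begin{pmatrix}\e^{-Z}&0\\0&\e^{Z}\end{pmatrix}Y(p)^{-1},\qquad Z=\int_p^{p'}\Pi\,\d q .
\eeq
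The complex exponential is definable on the strip $|\Im Z|<M$. Taking limits and a product of bounded length, we see that $T$ is definable on a dense subset of the open set $\{{\mathcal A}<M\}$. Since $T$ is continuous, it is definable on the whole set.
\end{proof}

Now let $V$ be as in Theorem~\ref{T2}, and let $E\le E_k(V)$. We claim that
\beq\label{BND}
\int_\R(E-V)_+^{1/2}\,\d q<M(N,k).
\eeq
There are at most $N$ intervals on which $V<E$. Take one of length $\ell$, on which $\max(E-V)=\mu$. By Markov's inequality, $E-V\ge\mu/2$ on a subinterval of length $\ell/(4N^2)$. A real solution has at most $k+1$ zeros. So Sturm's comparison theorem bounds $\ell\mu^{1/2}$, which proves (\ref{BND}).

On the open definable set (\ref{BND}), Lemma~\ref{L9} makes $T(V-E;0,q)$ definable jointly in $(V,E,q)$, for all real $q$. The number $E$ is an eigenvalue exactly when some non-zero solution is bounded on $\R$, and this is a definable condition. The integral (\ref{BND}) increases with $E$. So $E_k(V)$ is the $(k+1)$-th smallest element of a definable set, and it is definable.

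The eigenfunction is then definable up to a factor. Let $\psi$ be the solution with fixed Cauchy data at $0$. Its norm is obtained as a limit from
\[
\int_a^b\psi^2\,\d q=\bigl[\psi'\,\partial_E\psi-\psi\,\partial_E\psi'\bigr]_a^b .
\]
We fix the sign by requiring positivity near $+\infty$. This proves Theorem~\ref{T2}(i).

\subsection{The spectral determinants and zeta functions}

On the set (\ref{BND}), with $\lambda=-E$, the canonical solutions recessive at $\pm\infty$ are singled out by limit conditions. These conditions involve only $T$ and classical actions, so the solutions are definable. For $N>2$ their Wronskian is an entire function of $\lambda$, of order $\frac12+\frac1N<1$, with simple zeros at the $-E_j(V)$ \cite{S}. Its logarithmic derivatives are the zeta-values, up to constant factors. This proves (ii).

For even $V$, the basic identities recalled in \cite{V} are $D^-(\lambda)=\Psi_\lambda(0)$ and $D^+(\lambda)=-\Psi_\lambda'(0)$. Here $\Psi_\lambda$ is the solution recessive at $+\infty$, normalized by the zeta-regularized action. That action differs from $-S$ in (W3) by a constant, which is a polynomial in the coefficients of $Q$ and in $u^{-1/2}$ and $\log u$, with $u$ the leading coefficient. So $D^\pm$ are definable. This proves (iii) and completes Theorem~\ref{T2}. \qed

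\medskip
The general properties of o-minimal structures \cite{DM} now give two consequences. Let $F$ be any polynomial of bounded degree in the couplings, in finitely many of the functions of Theorem~\ref{T2}, and in their derivatives up to a bounded order.

\medskip\noindent{\sl Uniform finiteness.} The sets $\{F=0\}$ and $\{F>0\}$ have a bounded number of connected components. The bound does not depend on the coefficients of $F$. The same holds for their intersections with algebraic sets of bounded degree. Since the eigenvalues are analytic in the couplings, this gives the bound on avoided crossings stated in Sec.~1. It also bounds the number of isolated solutions of a resonance relation $\sum_{j\le k}n_jE_j=0$ on a line of potentials, independently of the integers $n_j$.

\medskip\noindent{\sl Existence of all singular limits.} Let the couplings follow any definable path, for instance one built from powers, exponentials and logarithms of a parameter $g\to0^+$. Then $F$ is eventually monotone, so it has a finite or infinite limit. The germs at $g=0^+$ of all these quantities lie in a single Hardy field. Thus any two of them are asymptotically comparable, and no cancellation among them can leave an oscillating remainder.

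\subsection{Concluding remarks}

The theorem cannot be improved in two respects. First, $\R_{\rm an,exp}$ itself is too small. In that structure an asymptotic power series must converge \cite{DMM}, whereas the series of \cite{BW} diverges. Second, the bound on the oscillation is necessary, since $D^\pm$ have infinitely many zeros on the real line. Even without that bound, the proof of Lemma~\ref{L9} writes $T$, on a dense definable set, as a sum of boundedly many terms $A\,\e^Z$, with $A$ definable and $Z$ a classical action. So at all quantum numbers and all complex couplings, the only source of oscillation is the exponential of the classical actions.

Our bounds are not effective, because they come from a compactness argument. The proof also does not reach sums over the whole spectrum other than the determinants and integer zeta-values. In particular, it leaves open the tameness of the partition function, which was also asked about in \cite{DGS}.

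\end{document}
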